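\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\ebf}{\mathbf{e}}
\newcommand{\fb}{\mathbf{f}}
\newcommand{\gb}{\mathbf{g}}
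\newcommand{\HH}{\mathbf{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Integrality of higher Green functions]{Integrality and Factorization of Higher Green Functions at a CM point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gross and Zagier conjectured that the normalized value of a higher Green function at a pair of CM points is $\log|\alpha|$, with $\alpha$ in the compositum of the two ring class fields. By work of Li and of Bruinier, Li and Yang, this holds up to an unspecified denominator that depends on the points. We remove the denominator for all weights, levels and discriminants. In level one this proves the precise form of the conjecture, with twice the predicted constant, which is best possible. We also determine the valuations of $\alpha$, except at primes dividing both the level and a discriminant. For arbitrary CM points on orthogonal Shimura varieties we show that the denominator divides $12$.
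\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A difference $j(z_1)-j(z_2)$ of singular moduli lies in the compositum of two ring class fields, and its valuations count isomorphisms between reductions of elliptic curves \cite{GZ85}. We prove both statements for the higher weight analogues of $\log|j(z_1)-j(z_2)|^2$.

\subsection{Conjecture and Results}
Let $N,r\in\Nb$, and let $f=\sum c(m)q^m$ be a weakly holomorphic modular form of weight $-2r$ on $\Gamma_0(N)$ whose only pole is at $\infty$. Let $L$ be the ring of integral $2\times2$ matrices with lower left entry divisible by $N$. The higher Green function of $f$ is
\begin{equation}\label{eq:G}
G_{r+1,f}(z_1,z_2):=-2\sum_{m\ge1}c(-m)m^r\sum_{\substack{\lambda\in L/\pm1\\ \det\lambda=m}}
\mathscr Q_r\left(1+\frac{|z_1-\lambda z_2|^2}{2\Im(z_1)\Im(\lambda z_2)}\right).
\end{equation}
Here $\mathscr Q_r$ is the Legendre function of the second kind, and $\mathscr P_r$ will be the Legendre polynomial.

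A CM point $z_i\in\Hb$ on $X_0(N)$ is the root of a positive definite form
\[
q_i=Na_iX^2+b_iXY+c_iY^2,\qquad \gcd(a_i,b_i,c_i)=1 .
\]
Let $d_i$ be the discriminant of $q_i$, let $\Oc_i\subset E_i$ be the order of discriminant $d_i$, and let $H_i\subset\Cb$ be its ring class field. Put
\[
D:=d_1d_2,\qquad H:=H_1H_2,\qquad u_i:=\tfrac12\#\Oc_i^\times .
\]
We set $u:=u_1u_2$, except that $u:=u_1$ when $d_1=d_2$ and $\gcd(N,D)>1$.

\begin{thm}\label{thm:GZ}
Suppose that $c(-m)\in\Zb$ for all $m\geq 1$, and that $z_1\ne\lambda z_2$ for all $\lambda\in L$ with $\det\lambda>0$ and $c(-\det\lambda)\neq0$. Then there is $\alpha\in H^\times$, unique up to roots of unity, such that
\[
\sigma(\sqrt D)^r\,G_{r+1,f}(z_1^\sigma,z_2^\sigma)=2u\log|\sigma(\alpha)|
\qquad\text{for all }\sigma\in\Gal(H/\Qb).
\]
\end{thm}

To describe the valuations of $\alpha$, fix a prime of $H$ above $p$. Let $\Rc$ be the ring of integers in a finite extension of the completed maximal unramified extension of $H$ at this prime, and let $\varpi$ be a uniformizer. Choose $\Rc$ so that each $z_i$ comes from an elliptic curve $\mathcal E_i$ over $\Rc$ with a cyclic subgroup $C_i$ of order $N$. Let $[\sqrt{d_i}]$ be the endomorphism of $\mathcal E_i$ that acts on the Lie algebra by $\sqrt{d_i}\in H\cap\Hb$. Let $\Hom_k(m)$ be the set of isogenies $\phi:\mathcal E_1\to\mathcal E_2$ of degree $m$ over $\Rc/\varpi^k$ that map $C_1$ into $C_2$, and put
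\[
n(\phi):=-\tfrac12\tr\big(\phi^\vee[\sqrt{d_2}]\,\phi\,[\sqrt{d_1}]\big).
\]

\begin{thm}\label{thm:factor}
If $p\nmid\gcd(N,D)$, then the number $\alpha$ of Theorem \ref{thm:GZ} satisfies
\begin{equation}\label{eq:factor}
2u\cdot\ord_\varpi(\alpha)=\sum_{m\ge1}c(-m)\sum_{k\ge1}\ \sum_{\phi\in\Hom_k(m)}(m\sqrt D)^r\,
\mathscr P_r\left(\frac{n(\phi)}{m\sqrt D}\right).
\end{equation}
\end{thm}

For $N=1$, and more generally for $\gcd(N,D)=1$, this is the complete factorization.

\begin{rmk}
The factor $2$ in Theorem \ref{thm:GZ} cannot be replaced by a proper multiple. For $N=1$, $r=2$, $f=E_4^2/\Delta$ and $(d_1,d_2)=(-7,-11)$, the formula of \cite[V.1]{GKZ87} gives $\alpha=7^{35}\,13^{-1}\,17^{-25}\,19^{-37}$, and $13$ is unramified in $H$.
\end{rmk}

The conjecture goes back to \cite[V.4]{GZ86} and \cite[V.1]{GKZ87}. Its precise form for $N=1$ is \cite[Conjecture 1.1]{BEY21}, which asserts that $D^{r/2}G_{r+1,f}(z_1,z_2)=u_1u_2\log|\alpha|$ for some $\alpha\in H$. This follows from Theorem \ref{thm:GZ}.\footnote{Some authors sum over both signs of $\lambda$ in \eqref{eq:G}. That doubles $G_{r+1,f}$ and weakens the assertion.}

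Averages over Galois orbits were studied in \cite{GKZ87,Li22,BEY21}. For $E_1=E_2$, Zhang \cite{Zhang97} interpreted the values as local heights of Heegner cycles. Viazovska proved algebraicity in that case, and the precise conjecture when $d_1=d_2$ is a prime discriminant \cite{Via11,Via19}. Geometric proofs of cases with $r=1$ are given in \cite{Mellit08,BF25,DK25}. For individual points in general, Li \cite[Theorem 1.1]{Li23} proved that
\[
D^{r/2}G_{r+1,f}(z_1,z_2)=\frac1\kappa\log|\alpha|,\qquad \alpha\in H,
\]
when $N=1$ and either $r$ is even or one $d_i$ is fundamental. Bruinier, Li and Yang \cite{BLY25} extended algebraicity to all levels and discriminants, and factored the average over the $\Gal(H/E_1E_2)$-orbit. In both papers $\kappa$ is an unspecified integer depending on the discriminants. The new content of Theorems \ref{thm:GZ} and \ref{thm:factor} is the removal of $\kappa$ and the factorization at a single point.

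Our method also bounds the denominator on any orthogonal Shimura variety. Let $V$ be a rational quadratic space of signature $(n,2)$. Let $F\subset\Rb$ be totally real of degree $d$, and let $W$ be a binary $F$-quadratic space of signature $((0,2),(2,0),\dots,(2,0))$ with CM field $E$. Write $W_\Qb$ for $W$ with the trace form, and suppose $V=W_\Qb\oplus V_0$. The plane $z_0=W\otimes_F\Rb$ gives CM points $[z_0,t]$ for $t\in\hat E^\times$. We normalize the Artin symbol so that $\sigma_t[z_0,1]=[z_0,t]$. For a negative plane $z$ define the harmonic polynomial
\begin{equation}\label{eq:zonal}
p_z(x):=\sum_{s=0}^r(-1)^s\binom{r+n/2-1}{s}\binom rs Q(x_{z^\perp})^{r-s}Q(x_z)^s .
\end{equation}
The polynomial $p_{z_0}$ maps $V$ to $F$. We write $\Phi^r_L$ for the higher Green function of \cite{BEY21,Li23}, see \eqref{eq:Phir}.

\begin{thm}\label{thm:orth}
Let $L\subset V$ be any even lattice, and let $f\in M^!_{1-n/2-2r,\bar\rho_L}$ have integral Fourier coefficients. Suppose that $[z_0,1]$ lies on none of the special divisors occurring in the principal part of $f$. Let $\lambda_1,\dots,\lambda_d$ be any basis of $F$ with $p_{z_0}(L')\subset\sum_j\Zb\lambda_j$. Then there are $\alpha_j\in (E^{\ab})^\times$, fixed by all $\sigma_t$ with $tf=f$, such that
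\[
\Phi^r_L(z_0,t,f)=\frac1{12}\sum_{j=1}^d\lambda_j\log|\sigma_t(\alpha_j)|\qquad\text{for all }t\in\hat E^\times .
\]
\end{thm}

This is an integral form of \cite[Conjecture 1.6]{Li23}, in which both the coefficients and the class field are prescribed.

\subsection{Ideas}
We allow the inputs of the regularized theta lift to have polynomial coefficients, and call them weighted forms. The value $\Phi_L^r(z_0,1,f)$ is the lift of the weighted form $fp_{z_0}$. The proof then has three parts.

\begin{itemize}
\item On a Shimura variety over $F$, the lift of a weighted form is the logarithm of the norm of a meromorphic modular form $\Psi$. This is a variant of Bruinier's lift \cite{Br12}. We reach the CM point by Borcherds' embedding trick \cite{Borcherds98}, first applied to this problem by Viazovska. From \cite{Li23} we take the use of differences of theta series over $F$, together with a partition of unity on the diagonal. We divide $\Psi$ by its translate under an element of the spin group. By the congruence subgroup property, this quotient is a rational function over $F$, without any passage to a power.

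\item Every weighted form is congruent, modulo any prime power, to a form of higher level without polynomial coefficients (Proposition \ref{prop:dense}). This is an analogue of Soul\'e's twisting of cyclotomic units \cite{Soule81}. It absorbs all the denominators created by the partition of unity. It also exhibits $\alpha^{48u}$ as an $\ell$-adic limit of CM values of Borcherds products, which gives the factorization.

\item On $X_0(N)^2$, the obstruction to extracting the $48u$-th root can be read off at the cusps. It vanishes because $r\ge1$.
\end{itemize}

\subsection{Outlook and Organization}
We do not compute the valuations at primes dividing $\gcd(N,D)$. This is also the reason for the exception in the definition of $u$. We do not claim that $12$ is optimal in Theorem \ref{thm:orth}.

Section \ref{sec:prelim} introduces weighted forms and proves the congruence. Section \ref{sec:func} studies their theta lifts, and section \ref{sec:alg} their CM values. Section \ref{sec:mod} treats the product of modular curves. The three theorems are proved in section \ref{sec:pfs}.

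\section{Preliminary}\label{sec:prelim}

We write $\ebf(x)=e^{2\pi ix}$, $q=\ebf(\tau)$, $v=\Im(\tau)$, and use a hat for $\otimes\hat\Zb$.

\subsection{Weighted Modular Forms}
Let $(V,Q)$ be a rational quadratic space. For an even lattice $L\subset V$, let $\rho_L$ be the Weil representation under which the theta series of $L$ transforms. We regard $f\in M^!_{k,\bar\rho_L}$ as a function $f(\tau,\mu)$ of $\mu\in\hat V$ that is $\hat L$-periodic and supported on $\hat L'$. It is then also a form for every sublattice of finite index. We call $f$ a \emph{plain form} if it has rational Fourier coefficients, the lattice being arbitrary. Plain forms have bounded denominators, and $\mathrm O(\hat V)$ acts on them by $(hf)(\tau,\mu)=f(\tau,h^{-1}\mu)$.

Let $\square$ be the Laplacian on $V$, normalized by $\square Q=\dim V$. For a polynomial $p$ put
\begin{equation}\label{eq:bracket}
[p]:=\exp(-E_2\square/24)\,p=\exp(-\square/8\pi v)\exp(-E_2^*\square/24)\,p,
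\end{equation}
where $E_2=1-24q-\cdots$ and $E_2^*=E_2-3/(\pi v)$. A \emph{weighted form} of weight $k$ is a finite sum
\[
\fb(\tau,\mu;x)=\sum_if_i(\tau,\mu)\,[p_i](x),
\]
where $p_i$ is a homogeneous rational polynomial on $V$ and $f_i$ is plain of weight $k-\deg p_i$. For $\lambda\in V$ we write
\[
\fb(\tau,\lambda;\lambda)=\sum_mc_\fb(m,\lambda)q^m,\qquad c_\fb(\lambda):=c_\fb(-Q(\lambda),\lambda).
\]
We call $\fb$ \emph{integral} if all $c_\fb(m,\lambda)$ are integers. Every weighted form has a non-zero integer multiple that is integral. If $h\in\mathrm O(\hat V)$ fixes the $p_i$, we put $h\fb=\sum(hf_i)[p_i]$. This preserves integrality, since $V$ is dense in $\hat V$.

When $V$ has signature $(n,2)$, let $\Ac(V)$ be the group of integral weighted forms of weight $1-n/2$, and $\Mcal(V)$ the subgroup of plain ones. For these forms $c_\fb(-\lambda)=c_\fb(\lambda)$. Congruence modulo $M$ means congruence modulo $M\Ac(V)$.

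If $V=V_1\oplus U$ with $U$ positive definite, define the contraction
\[
(\pi_U\fb)(\tau,\mu;x):=\sum_{y\in U}\fb(\tau,\mu+y;x+y)\,q^{Q(y)} .
\]
By \eqref{eq:bracket} and \cite[Theorem 4.1]{Borcherds98}, a theta series of $U$ with coefficients $[p](y)$ is modular of weight $\frac12\dim U+\deg p$. Since $[p_1p_2]=[p_1][p_2]$ for polynomials on orthogonal summands, $\pi_U$ maps $\Ac(V)$ to $\Ac(V_1)$ and $\Mcal(V)$ to $\Mcal(V_1)$. Moreover,
\begin{equation}\label{eq:cpi}
c_{\pi_U\fb}(\lambda)=\sum_{y\in U}c_\fb(\lambda+y).
\end{equation}

\subsection{A Congruence}

\begin{prop}\label{prop:dense}
Let $\fb=\sum f_i[p_i]\in\Ac(V)$, and let $M$ be a power of a prime $\ell$. Then there is $g\in\Mcal(V)$ with $g\equiv\fb\bmod M$.

Suppose that $J\subset\mathrm O(\hat V)$ is a subgroup that is trivial at $\ell$ and fixes all $f_i$, and that $\iota:\Ac(V)\to\Zb^s$ is a homomorphism with $\iota(\fb)=0$. Then $g$ can be taken $J$-invariant with $\iota(g)=0$.
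\end{prop}

\begin{proof}
\emph{Step 1.} Consider the lattice $\Zb$ with $Q(x)=ax^2$, where $a\in\Nb$, and fix $j\ge0$. The letter $C$ denotes positive integers depending only on $a$ and $j$. For $M\ge5$ we construct a weakly holomorphic matrix-valued form $T_M$ of weight $j$ and type $\Hom(\bar\rho_\Zb,\bar\rho_{M\Zb})$ such that, coefficientwise,
\begin{equation}\label{eq:TM}
T_M(x,\mu)\equiv 1_{\mu+\Zb}(x)\,[x^j]\pmod{\tfrac MC\Zb}
\qquad\text{for }x\in(M\Zb)',\ \mu\in\Zb'/\Zb .
\end{equation}

Put $\zeta=\ebf(z)$ and $\theta_\mu(\tau,z)=\sum_{x\in\mu+\Zb}q^{ax^2}\zeta^{2ax}$. Let $\vartheta(z)=2\pi i\,\eta^3z+\cdots$ be the odd Jacobi theta function and $\xi=\vartheta'/(2\pi i\vartheta)$. Define $J_\mu$ to be $j!$ times the coefficient of $Y^j$ in
\[
\exp\Big(-\frac{E_2Y^2}{48a}-M\xi Y\Big)\ \theta_\mu\Big(\tau,Mz+\frac Y{4\pi ia}\Big).
\]
We have $\xi(z+\tau)=\xi(z)-1$ and $\xi(\gamma\tau,z/(c\tau+d))=(c\tau+d)\xi+cz$. Together with the transformation law of $E_2$, these identities show that the exponential cancels all terms involving $Y$ in the automorphy factor of $\theta_\mu$. Hence $(J_\mu)$ is a meromorphic Jacobi form of weight $j+\frac12$ and index $aM^2$, with the same representation as $(\theta_\mu)$. Its poles lie in $\Zb\tau+\Zb$ and have order at most $j$. The ring $\mathcal S=\Zb[\zeta^{\pm1},(1-\zeta)^{-1}]((q^{1/4a}))$ contains $2\xi$, so
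\begin{equation}\label{eq:Jmu}
J_\mu\equiv\sum_{x\in\mu+\Zb}[x^j]\,q^{ax^2}\zeta^{2aMx}\pmod{\tfrac MC\mathcal S}.
\end{equation}

We remove the poles. The weak Jacobi forms
\[
\phi_2=\vartheta(2z)/\vartheta(z),\qquad \phi_3=\vartheta(3z)/\vartheta(z),\qquad \phi_1=19\phi_3^3-2\phi_2^8
\]
have weight $0$, indices $\frac32,4,12$, and values $2,3,1$ at $z=0$. For $1\le k\le j$ write $2aM^2+k=3e_2+8e_3+24e_1$ with $0\le e_2<8$, $0\le e_3<3$ and $e_1\ge0$. Then
\[
\chi_k=(\eta^3/\vartheta)^k\phi_1^{e_1}\phi_2^{e_2}\phi_3^{e_3}
\]
has weight $k$ and index $aM^2$. Since $e_2\equiv k\bmod 2$, it has trivial character and lies in $\mathcal S$. Its poles lie in $\Zb\tau+\Zb$, and its leading term is $2^{e_2}3^{e_3}(2\pi iz)^{-k}$.

Suppose $(J_\mu)$ has a pole of order $k\geq1$. The coefficient of $(2\pi iz)^{-k}$ is a weakly holomorphic form of weight $j+\frac12-k$, and by \eqref{eq:Jmu} its coefficients lie in $\frac MC\Zb$. Subtracting its product with $2^{-e_2}3^{-e_3}\chi_k$ lowers the order of the pole and preserves \eqref{eq:Jmu}, with a larger $C$. After at most $j$ steps, $J_\mu$ is holomorphic in $z$. Its theta decomposition $J_\mu=\sum_xT_M(x,\mu)q^{ax^2}\zeta^{2aMx}$ gives \eqref{eq:TM}.

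\emph{Step 2.} Now let $M$ run through the powers of $\ell$. A Weil representation is the tensor product of its $\ell$-part and its prime-to-$\ell$ part, and the latter is the same for $\Zb$ and $M\Zb$. Take the partial trace of $T_M$ over this factor and divide by its dimension. The result acts on the $\ell$-part only and satisfies \eqref{eq:TM} $\ell$-adically. Every non-zero integer is a positive integer times the square of an $\ell$-adic unit. So such an operator also exists for $a<0$: rescale $x$ by this unit, and approximate its $j$-th power by integers.

\emph{Step 3.} Choose an orthogonal basis of $V$ spanning a lattice to which all $f_i$ belong. We may assume that the $p_i$ are monomials in this basis. Apply to $f_i$ the tensor product of the corresponding operators from Step 2, and sum over $i$. We obtain $J$-invariant plain forms whose coefficients converge $\ell$-adically to the $c_\fb(m,\lambda)$, uniformly in $(m,\lambda)$. Multiplying by integers that are $\ell$-adically close to $1$ clears the other denominators. Thus for every $k$ there is $g\in\Mcal(V)^J$ with $g\equiv\fb\bmod\ell^k$.

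Finally, let $\Lambda=\iota(\Mcal(V)^J)$. Then $\iota(g)\in\Lambda\cap\ell^k\Zb^s$, which is contained in $M\Lambda$ for the given $M$ once $k$ is large. Subtracting an element of $M\Mcal(V)^J$ gives $\iota(g)=0$.
\end{proof}

In particular, $\Ac(V)/\Mcal(V)$ is divisible. As it is torsion-free, it is a $\Qb$-vector space.

\subsection{Quadratic Spaces and Shimura Varieties}\label{subsec:Sh}
Let $F\subset\Rb$ be totally real. We call an $F$-quadratic space $(V,Q_F)$ \emph{admissible} if its signature is $((n,2),(n+2,0),\dots,(n+2,0))$. Put $V_\Qb=(V,\tr Q_F)$. A weighted form on $V_\Qb$ is \emph{radial} if it depends on $x$ only through $Q_F(x)$. This property is preserved by $\square$ and by contraction along totally positive $F$-subspaces.

Let $\HH_V=\mathrm{Res}_{F/\Qb}\GSpin_V$. Let $\Db_V$ be the space of oriented negative planes in $V\otimes_F\Rb$. It is the quotient by $\Cb^\times$ of the cone of $Z\in V\otimes_F\Cb$ with $(Z,Z)=0>(Z,\bar Z)$. Let $X_V$ be the tower of Shimura varieties $\HH_V(\Qb)\backslash\Db_V\times\HH_V(\hat\Qb)/K$. A meromorphic modular form of weight $k\in\Zb$ is a meromorphic function $\Psi(Z,h)$, homogeneous of degree $-k$ in $Z$, that is invariant under $\HH_V(\Qb)$ and some $K$. We put $(h'\Psi)(Z,h)=\Psi(Z,hh')$. We use the following facts.

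\begin{enumerate}
\item[(S1)] The tower $X_V$ has a canonical model over its reflex field, which is $F$ for $n\geq 1$ and the CM field of $V$ for $n=0$. The Hecke translations, the line bundles of modular forms, the weighted special divisors, and the maps $X_V\to X_{V\oplus U}$ and $X_V\to X_{V_\Qb}$ are defined over this field. For $n\ge1$, the group $\Spin_V(\hat F)$ acts trivially on the set of connected components. See \cite{Deligne79,Milne90,Kudla97}.

\item[(S2)] Suppose $\dim V\ge10$. Then $\Spin_V$ has real rank two, and its arithmetic subgroups have finite abelianization. Its congruence kernel is central by Kneser \cite{Kneser79}. It is therefore trivial by \cite[Main Theorem]{PR96}, since $\Spin(n,2)$ is not topologically simply connected. Consequently, every character of the group uniformizing a component of $X_V$ becomes trivial at some higher level. On each component, holomorphic functions are constant and meromorphic modular forms are algebraic, by compactness or by Koecher's principle.
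\end{enumerate}

\section{Functions}\label{sec:func}

\subsection{Regularized Theta Lifts}
Let $V$ be a rational quadratic space of signature $(n,2)$. Fix an orthogonal decomposition $V\otimes\Rb=V_1\oplus\dots\oplus V_e$ with $V_j$ positive definite for $j\ge2$. Let $Q_j$ be the quadratic form on $V_j$ and $\kappa_j=\frac12\dim V_j$. Let $\fb$ be a real linear combination of weighted forms of weight $1-n/2$ that depends on $x$ only through $Q_1,\dots,Q_e$.

For a family of functions $\Xi_\lambda(\tau_1,\dots,\tau_e)$, $\lambda \in V$, put
\[
\Dc_\fb\Xi:=\sum_{\lambda\in V}\fb(\tau,\lambda;D_1,\dots,D_e)\,\Xi_\lambda\Big|_{\tau_1=\dots=\tau_e=\tau},
\]
where $D_j=(2\pi i)^{-1}\partial_{\tau_j}$ is substituted for $Q_j$. We have $\square Q_j^a=2a(a-1+\kappa_j)Q_j^{a-1}$. So this substitution turns $\exp(-\square/8\pi v)Q_j^a$ into $(-4\pi)^{-a}R^a_{\kappa_j}$, where $R_k=2i\partial_\tau+k/v$ is the raising operator. By \eqref{eq:bracket}, it follows that $\Dc_\fb\Xi$ has weight $2$ whenever the coset sums of $\Xi$ have weight $(\kappa_1,\dots,\kappa_e)$ and type $\rho_L$ under the diagonal action of the modular group. Also, $\Dc_\fb$ commutes with multiplication by antiholomorphic functions.

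For a negative plane $z\subset V_1$, put $R(\lambda,z)=-Q(\lambda_z)$ and
\[
\Xi_\lambda(z):=v_1^{-1}e^{-4\pi R(\lambda,z)v_1}\,\ebf\Big(\sum_jQ_j(\lambda)\tau_j\Big).
\]
The coset sums are $v_1^{-2}$ times a Siegel theta function of weight $(\kappa_1-2,\kappa_2,\dots,\kappa_e)$. Hence $\Dc_\fb\Xi(z)\,d^2\tau$ is $\SL_2(\Zb)$-invariant, where $d^2\tau$ is Lebesgue measure. With $\Fc_T$ the standard fundamental domain truncated at height $T$, define
\[
\Phi(z,\fb):=\lim_{T\to\infty}\Big(\int_{\Fc_T}\Dc_\fb\Xi(z)\,d^2\tau-\log T\sum_{\lambda\perp z}c_\fb(\lambda)\Big)\in\Rb .
\]
The integrand is unchanged if the decomposition is refined. Suppose that $U\perp z$ is a rational subspace such that $U\otimes\Rb$ is the sum of its intersections with the $V_j$. Since $D_j\circ\ebf(Q_j(y)\tau_j)=\ebf(Q_j(y)\tau_j)(D_j+Q_j(y))$, the integrands for $\fb$ and $\pi_U\fb$ agree, and
\begin{equation}\label{eq:seesaw}
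\Phi(z,\fb)=\Phi(z,\pi_U\fb).
\end{equation}

\begin{lemma}\label{lemma:sing}
The limit exists. There is a smooth function $S$ of $z$ such that, for all $z$,
\[
\Phi(z,\fb)=S(z)+\sum_{\lambda\not\perp z}c_\fb(\lambda)\,\Gamma(0,4\pi R(\lambda,z)).
\]
\end{lemma}

\begin{proof}
The region $v\le1$ contributes a smooth function. For $v\ge1$, integrating over $\Re(\tau)$ leaves
\[
\sum_\lambda\Big(c_\fb(\lambda)+\sum_{i\ge1}c_i(\lambda)\partial_v^i\Big)\big(v^{-1}e^{-4\pi R(\lambda,z)v}\big).
\]
Here $\lambda$ runs through lattice vectors with $Q(\lambda)$ bounded above. The $c_i(\lambda)$ are independent of $z$, and all coefficients are $O(e^{C\|\lambda\|})$. The sum therefore converges normally. A term with $i\ge1$ is a derivative in $v$, and its primitive tends to $0$ as $v\to\infty$, even when $R(\lambda,z)=0$. It thus contributes only a boundary value at $v=1$, which is smooth in $z$. The remaining terms give the incomplete gamma functions and the multiple of $\log T$.
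\end{proof}

\subsection{Higher Green Functions}
Let $f\in M^!_{1-n/2-2r,\bar\rho_L}$. Take $V_1=z$, $V_2=z^\perp$ and $\fb=fp_z=f[p_z]$. Then $\Xi_\lambda=v_1^{-1}\ebf(Q_1(\lambda)\bar\tau_1+Q_2(\lambda)\tau_2)$ and $D_1^sv_1^{-1}=s!\,(4\pi v_1)^{-s}v_1^{-1}$. By \eqref{eq:zonal}, the operator $p_z(D_1,D_2)$ therefore acts on the diagonal as $(-4\pi)^{-r}R^r_{n/2}$ in $\tau_2$. With $\Theta_L$ the Siegel theta function, we get
\begin{equation}\label{eq:Phir}
\Phi(z,(hf)p_z)=(-4\pi)^{-r}\int^{\mathrm{reg}}\sum_\mu f_\mu\,R^r_{n/2-1}\Theta_{L,\mu}(\tau,z,h)\,\frac{d^2\tau}{v^2}=\Phi_L^r(z,h,f).
\end{equation}
The last equality is the integral representation of the higher Green function \cite[section 3.3]{Li23}.

\subsection{Meromorphic Modular Forms}
Let $V$ be admissible over $F$, and let $\fb\in\Ac(V_\Qb)$ be radial. We decompose $V\otimes_\Qb\Rb$ according to the real places of $F$. A meromorphic modular form $\Psi$ on $X_V$ is \emph{attached to} $\fb$ if it has weight $c_\fb(0)$ and $\Psi(\cdot,h)$ has divisor $\sum_{\lambda\ne0}c_{h\fb}(\lambda)\,\lambda^\perp$ for all $h$. As $\fb$ is radial, this is a finite sum of weighted special divisors, so it is defined over $F$.

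\begin{prop}\label{prop:Psi}
If $\dim_FV\ge10$, there is a form $\Psi$ attached to $\fb$ such that, off its divisor,
\[
\Phi(z,h\fb)=-\log\big(|\Psi(Z,h)|^2\,|(Z,\bar Z)|^{c_\fb(0)}\big)
\]
for generic $z$. Any two forms attached to $\fb$ differ by a locally constant factor.
\end{prop}

\begin{proof}
Put $\Omega=-dd^c\log|(Z,\bar Z)|$. Let $\varphi^0(\lambda)$ be the Kudla--Millson form on $\Db_V$, multiplied by $e^{2\pi Q_1(\lambda)}$. By \cite[section 4]{Kudla03}, it has weight $\kappa_1$, it equals $dd^c\,\Gamma(0,4\pi R(\lambda,z))$ off $\lambda^\perp$, and $\varphi^0(0)=-\Omega$. Put
\[
\Xi'_\lambda=\varphi^0(\sqrt{v_1}\lambda)\,\ebf\Big(\sum_j Q_j(\lambda)\tau_j\Big).
\]
Differentiating in $v_1$ gives $dd^c\,\Xi_\lambda=2i\,\partial_{\bar\tau_1}\Xi'_\lambda$. The coefficients of $\Dc_\fb$ are holomorphic, and $\Xi'$ is holomorphic in $\tau_j$ for $j\ge2$. Hence $dd^c\Dc_\fb\Xi=2i\,\partial_{\bar\tau}\Dc_\fb\Xi'$. Since $\Dc_\fb\Xi'$ has weight $2$, Stokes' theorem gives
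\[
dd^c\Phi(z,\fb)=-\lim_{T\to\infty}\int_0^1\Dc_\fb\Xi'(x+iT)\,dx=c_\fb(0)\,\Omega
\]
outside a locally finite union of divisors $\lambda^\perp$.

Now $R(\lambda,z)=|(\lambda,Z)|^2/|(Z,\bar Z)|$. By Lemma \ref{lemma:sing}, the function $\Phi+c_\fb(0)\log|(Z,\bar Z)|$ is pluriharmonic apart from the singularities $-\sum c_\fb(\lambda)\log|(\lambda,Z)|^2$. Each component of $\Db_V$ is a contractible Stein manifold. So this function is $-\log|\Psi|^2$ with $\Psi$ meromorphic of the required degree and divisor. The arithmetic group acts on $\Psi$ by a character, which becomes trivial at a higher level by (S2). We apply this to each of the finitely many components. The last assertion also follows from (S2).
\end{proof}

Suppose $V=V_1\oplus U$ over $F$ with $U$ totally positive, and let $\Psi$ be attached to $\fb$. Its \emph{quasi-pullback} (compare \cite{Ma19}) is
\[
\pi_U\Psi:=\Big(\Psi(Z,h)\prod_{0\ne y\in U}(y,Z)^{-c_\fb(y)}\Big)\Big|_{X_{V_1}} .
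\]
By \eqref{eq:cpi} it is attached to $\pi_U\fb$. The construction is multiplicative and commutes with $\HH_{V_1}(\hat\Qb)$. It also satisfies $\pi_{U\oplus U'}=\pi_U\pi_{U'}$.

\section{CM Values of Weighted Forms}\label{sec:alg}

\subsection{Normalized Products}
Keep the last notation, with $\dim V\ge10$, and let $h\in\Spin_U(\hat F)$. Put
\[
\pi_h\fb:=\pi_U(\fb-h\fb),\qquad B_h(\fb):=\pi_U(\Psi/h\Psi).
\]

\begin{prop}\label{prop:B}
The form $B_h(\fb)$ is attached to $\pi_h\fb$ and does not depend on the choice of $\Psi$. The map $B_h$ is an $\HH_{V_1}(\hat\Qb)$-equivariant homomorphism. If $c_{\pi_h\fb}(0)=0$, then $B_h(\fb)$ is a rational function on $X_{V_1}$ defined over the reflex field, and
\[
\log|B_h(\fb)(z,1)|=-\tfrac12\Phi(z,\pi_h\fb)\qquad\text{whenever }z^\perp\cap V_1=0 .
\]
\end{prop}

\begin{proof}
By (S1), $h$ fixes every locally constant function, so $\Psi/h\Psi$ is independent of $\Psi$. This gives the first two assertions, because $h$ commutes with $\HH_{V_1}(\hat\Qb)$. Every conjugate of $\Psi$ under $\mathrm{Aut}(\Cb/F)$ is again attached to $\fb$. Hence $\Psi/h\Psi$ is a rational function defined over $F$.

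Put $e(y)=c_{\fb-h\fb}(y)$ for $y\in U$. Then $e(0)=0$, and $\sum e(y)=0$ by hypothesis. Choose $0 \neq y_0\in U$ orthogonal to no $y$ with $e(y)\ne0$. On $X_{V_1\oplus Fy_0}$, the product $\prod(y,Z)^{e(y)}$ is the constant $\prod(y,y_0)^{e(y)}\in F^\times$. Up to this constant, $B_h(\fb)$ is obtained by restricting $\Psi/h\Psi$ first to $X_{V_1\oplus Fy_0}$ and then to $X_{V_1}$. This proves rationality.

By Lemma \ref{lemma:sing}, $\Phi(z,\fb-h\fb)$ is the limit, as a generic $z'\in\Db_V$ tends to $z$, of
\[
\Phi(z',\fb-h\fb)+\sum_{y\ne0}e(y)\Big(\log\frac{4\pi|(y,Z')|^2}{|(Z',\bar Z')|}-\Gamma'(1)\Big).
\]
Since $\sum e(y)=0$, this limit is $-\log|B_h(\fb)(z,1)|^2$. Now apply \eqref{eq:seesaw}.
\end{proof}

Let $\Lambda,\Lambda_1,\Lambda_2$ be the Niemeier lattices with $72$, $48$ and $96$ roots. They lie in one spinor genus, so we may take $\hat\Lambda_i=h_i\hat\Lambda$ with $h_i\in\Spin_\Lambda(\hat\Qb)$. Their theta series satisfy
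\begin{equation}\label{eq:Niemeier}
\theta_{\Lambda_1}=\theta_\Lambda-24\Delta,\qquad\theta_{\Lambda_2}=\theta_\Lambda+24\Delta .
\end{equation}
For any rational space $V$ of signature $(n,2)$ and $g\in\Mcal(V)$, define
\[
\beta(g):=B_{h_1}\big(\Delta^{-1}g\otimes1_{\hat\Lambda}\big).
\]
This form is attached to $24g$. It is a normalization of the $48$-th power of the Borcherds product of $g$.

\begin{lemma}\label{lemma:compat}
\begin{enumerate}
\item If $V=V_1\oplus U$ over $\Qb$ and $g\in\Mcal(V)$, then $\pi_U\beta(g)=\beta(\pi_Ug)$.
\item Let $V=W\oplus U$ be admissible over $F$, with $W$ binary and $\dim V\ge10$. For $h\in\Spin_U(\hat F)$ and $g\in\Mcal(V_\Qb)$ we have $B_h(g)^{24}=\beta(\pi_hg)$ on $X_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Psi$ be attached to $\Delta^{-1}g\otimes1_{\hat\Lambda}$ on $V_\Qb\oplus(\Lambda\otimes\Qb)$. For (1), take the quasi-pullback of $\Psi/h_1\Psi$ along $U$ and $\Lambda$ in either order.

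For (2), note that $h$ and $h_1$ commute. With $\Psi'=\Psi/h\Psi$ and $\Psi''=\Psi/h_1\Psi$ we therefore have $\Psi'/h_1\Psi'=\Psi''/h\Psi''$. Take the quasi-pullback of this identity to $X_{W_\Qb}$. Since $\pi_U\Psi'$ is attached to $\Delta^{-1}\pi_hg\otimes1_{\hat\Lambda}$, the left side gives $\beta(\pi_hg)$. The restriction of $\pi_\Lambda\Psi''$ from $X_{V_\Qb}$ to $X_V$ is attached to $24g$. So the right side gives $B_h(24g)$ on $X_W$.
\end{proof}

\subsection{Integrality Result}
Let $W$, $E$ and $z_0$ be as in the introduction. No non-zero vector of $W$ is orthogonal to $z_0$. Let $\Ac_0(W)$ be the group of radial $\fb\in\Ac(W_\Qb)$ with $c_\fb(0)=0$.

\begin{thm}\label{thm:A}
There is a homomorphism $A:\Ac_0(W)\to(E^\ab)^\times$ such that
\[
\log|A(\fb)|=-12\,\Phi(z_0,\fb),\qquad\sigma_tA(\fb)=A(t\fb)\quad(t\in\hat E^\times),
\]
and such that $A(g)=\beta(g)(z_0,1)$ for plain $g$.
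\end{thm}

\begin{proof}
Put $k=4d$. Four copies of any positive definite rational form are equivalent to a sum of squares. So $F^4$, with the form $\tr(s_1^2+\dots+s_4^2)$, contains a lattice $S\cong\Zb^k$. Let $U=\Lambda\otimes F^4$, $P=\Lambda\otimes S\cong\Lambda^k$ and $V=W\oplus U$. We regard $h_1,h_2$ as elements of $\Spin_U(\hat F)$. Then $h_iP\cong\Lambda_i^k$.

The zeros of $X^k-(X\mp24)^k$ have real part $\pm12$, so these two polynomials are coprime. By \eqref{eq:Niemeier}, there are $g_1,g_2\in M^!_{-12k}$ with rational coefficients such that
\[
\sum_{i=1,2}g_i\,(\theta_\Lambda^k-\theta_{\Lambda_i}^k)=1 .
\]
For a radial form $\fb=\sum_jf_j[p_j(Q_F)]$ on $W_\Qb$, define radial forms on $V_\Qb$ by
\[
s_i'(\fb)=\sum_j(g_if_j\otimes1_{\hat P})\,[p_j(Q_F)] .
\]
The map $s'=\sum_i\pi_{h_i}s'_i$ preserves the part of top degree in $x$. It is therefore invertible on the $\Qb$-vector space of radial forms of the given weight. The maps $s_i=s'_i\circ s'^{-1}$ are linear and $\hat E^\times$-equivariant, they preserve plain forms, and $\sum_i\pi_{h_i}s_i(\fb)=\fb$.

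Let $\fb\in\Ac_0(W)$. The forms $s_i(\fb)$ need not be integral. But $\Ac(V_\Qb)/\Mcal(V_\Qb)$ is divisible by Proposition \ref{prop:dense}, so there is an \emph{integral} form $\gb_i$ that differs from $s_i(\fb)$ by a plain form. Consider $\iota(\gb)=c_{\pi_{h_i}\gb}(0)$ on integral radial forms. The quotient of its image by $\iota(\Mcal(V_\Qb))$ is divisible and finitely generated, hence zero. So we can also arrange that $\iota(\gb_i)=0$. Then $g=\fb-\sum\pi_{h_i}\gb_i$ is plain and integral, with $c_g(0)=0$. We define
\[
A(\fb):=\beta(g)(z_0,1)\prod_{i=1,2}B_{h_i}(\gb_i)(z_0,1)^{24}.
\]
Two choices of $\gb_i$ differ by an element of $\Mcal(V_\Qb)$. By Lemma \ref{lemma:compat}(2), $A(\fb)$ is independent of these choices. Hence $A$ is a homomorphism, and we may use $t\gb_i$ to compute $A(t\fb)$. For plain $\fb$ we may take $\gb_i=0$. The two formulas now follow from Proposition \ref{prop:B}.
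\end{proof}

\section{Products of Modular Curves}\label{sec:mod}

From now on $V=M_2(\Qb)$ and $Q=\det$, except in section \ref{subsec:pforth}. The group $\HH_V$ consists of pairs of matrices with equal determinant, acting by $\lambda\mapsto k_1\lambda k_2^{-1}$. We identify a component of $\Db_V$ with $\Hb^2$ through $Z=\smat{z_1}{-z_1z_2}{1}{-z_2}$. Then $\lambda^\perp$ is the curve $z_1=\lambda z_2$.

Let $L$ and $f$ be as in Theorem \ref{thm:GZ}. Put $K=\HH_V(\hat\Qb)\cap(\hat L^\times)^2$, and let $K^\ell$ be the subgroup that is trivial at $\ell$. Let $\Gamma$ be the closure of $\Gamma_0(N)$ in $\SL_2(\hat\Zb)$. Let $\mathscr F$ be the field of rational functions on $X_V$ over $\Qb$. On $\Hb^2\times\{1\}$ these are the modular functions for congruence subgroups with Fourier coefficients in $\Qb^\ab$. The action of $\hat\Zb^\times=\Gal(\Qb^\ab/\Qb)$ on the coefficients is given by pairs $(\delta,\delta)\in K$ of diagonal matrices.

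\subsection{The Input Forms}
For binary forms $B=\sum B_iX^iY^{2r-i}$ and $B'$ of degree $2r$, define the $\SL_2$-invariant pairing
\[
\langle B,B'\rangle=\binom{2r}r\sum_i(-1)^i\binom{2r}i^{-1}B_iB'_{2r-i}.
\]
If $B$ is integral and $\mathfrak q$ is a quadratic form, then $\langle B,\mathfrak q^r\rangle$ is a polynomial over $\Zb$ in the coefficients of $\mathfrak q$. Indeed, the coefficients that occur are integer multiples of
\[
\frac{(2i+j)!\,(2k+j)!}{(i+j+k)!\,i!\,j!\,k!},\qquad i+j+k=r .
\]
These are integers because $\lfloor2x+y\rfloor+\lfloor2z+y\rfloor\ge\lfloor x+y+z\rfloor$ for $x,y,z\in[0,1)$.

For quadratic forms $\mathfrak q_i=A_iX^2+B_iXY+C_iY^2$, let $\mathfrak d$ be the product of the discriminants and $n=2A_1C_2-B_1B_2+2C_1A_2$. Then
\begin{equation}\label{eq:Legendre}
\langle\mathfrak q_1^r,\mathfrak q_2^r\rangle=\mathfrak d^{r/2}\mathscr P_r\Big(\frac n{\sqrt{\mathfrak d}}\Big)
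=\sum_j\binom r{2j}\binom{2j}jn^{r-2j}\Big(\frac{n^2-\mathfrak d}4\Big)^j .
\end{equation}
By invariance and homogeneity it suffices to check this for $\mathfrak q_1=XY$, where the left side is $(-1)^r$ times the middle coefficient of $\mathfrak q_2^r$.

Let $\lambda^*$ be the adjugate of $\lambda$, and put
\[
P_{B,\mathfrak q}(\lambda):=\langle B,(\mathfrak q\circ\lambda^*)^r\rangle=\langle B\circ\lambda,\mathfrak q^r\rangle .
\]
This is a matrix coefficient of $\mathrm{Sym}^{2r}$, so it is harmonic of degree $2r$. Let $\Pb$ be the $\Zb$-span of the coefficients of the $P_{B,\mathfrak q}$, viewed as polynomials in $a,b,c$, where $\mathfrak q=NaX^2+bXY+cY^2$ and $B$ is integral. The group $K$ acts on $\Pb\otimes\Zb_\ell$ through its component at $\ell$. The definition shows:
\begin{itemize}
\item[(P)] On matrices with zero first (resp.\ second) column, only the term $a^r$ (resp.\ $c^r$) of $P_{B,\mathfrak q}$ survives. On matrices with zero second (resp.\ first) row, only the term $X^{2r}$ (resp.\ $Y^{2r}$) of $B$ contributes.
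\end{itemize}
Write $z_0$ for the CM point $(z_1,z_2)$ of Theorem \ref{thm:GZ}. By \eqref{eq:Legendre} and \eqref{eq:zonal},
\[
P_0:=P_{q_1^r,q_2}=D^{r/2}p_{z_0}.
\]

Let $\vec f=\sum_{\gamma\in\Gamma_0(N)\backslash\SL_2(\Zb)}(f|\gamma)\,\bar\rho_L(\gamma)^{-1}1_{\hat L}$. This form is $K$-invariant and has principal part $\sum_{m>0} c(-m)q^{-m}1_{\hat L}$. A form of negative weight is determined by its principal part, so $\vec f$ has rational coefficients by \cite{McGraw03}. For the same reason each $f|\gamma$ has coefficients in $\Qb(\mu_N)$. Unfolding the theta integral (\cite[sections 4 and 6]{BEY21}, \cite{BLY25}) gives
\begin{equation}\label{eq:PhiG}
\Phi^r_L(\,\cdot\,,\vec f\,)=-2\,G_{r+1,f}.
\end{equation}
The constant can be checked by comparing singularities, using Lemma \ref{lemma:sing}.

\begin{lemma}\label{lemma:input}
For $P\in\Pb$ we have $\vec fP\in\Ac(V)$, and $c_{\vec fP}(\lambda)$ is even for $\lambda=\smat0*00$. If $D$ is even, then $\frac12\vec fP_0\in\Ac(V)$.
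\end{lemma}

\begin{proof}
Fix a prime of $\Qb(\mu_N)$. Let $g$ be a weakly holomorphic form of negative weight on $\Gamma_0(N)$, defined over $\Qb(\mu_N)$. We first show that if all $g|\gamma$ have integral principal parts, then they are integral. If not, scale $g$ so that all $g|\gamma$ are integral and exactly $t\ge1$ of them have non-zero reduction. These reductions have no poles. The $t$-th elementary symmetric function of the $g|\gamma$ then has level one and negative weight, and its reduction is non-zero and has no pole. This is impossible, since such a form is $E_4^aE_6^b\Delta^{-c}$ times a polynomial in $j$, with $c\ge1$.

For $\gamma=\smat**c*$ put $s=N/\gcd(c,N)$. Then $\Delta(N\tau)|\gamma$ is $s^{-12}$ times an invertible integral series. Apply the preceding paragraph to $f$, and then to $f^{12k}\Delta(N\tau)^{2rk-1}$. Letting $k\to\infty$ shows that $s^{-2r}f|\gamma$ is integral.

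A partial Fourier transform identifies $\bar\rho_L$ with the permutation representation on $(\Zb/N\Zb)^2$, and $1_{\hat L}$ with the characteristic function of a cyclic subgroup of order $N$. It follows that $\bar\rho_L(\gamma)^{-1}1_{\hat L}$ is supported on
\[
L_s=L+\tfrac NsL'=\begin{pmatrix}\Zb&s^{-1}\Zb\\ Ns^{-1}\Zb&\Zb\end{pmatrix},
\]
where its values are $s^{-1}$ times roots of unity. For $\lambda\in L_s$, the coefficients of $s\cdot\mathfrak q\circ\lambda^*$ are integral linear forms in $a,b,c$. Hence $s^rP(\lambda)\in\Zb$. Since $2r\ge r+1$, each summand of $\vec fP$ is integral.

For $\lambda=\smat0*00$, the form $\mathfrak q\circ\lambda^*$ is a multiple of $Y^2$, and $\langle B,Y^{2r}\rangle=\binom{2r}rB_{2r}$ is even. Finally, $n\equiv\mathfrak d\bmod 2$ in \eqref{eq:Legendre}, so $s^rP_0(\lambda)$ is even when $D$ is.
\end{proof}

\subsection{Expansion at the Cusps}
In this subsection $(z_1,z_2)$ is a variable point. Let $\Mcal_0$ be the group of $g\in\Mcal(V)$ with $c_g(0)=0$. By Proposition \ref{prop:B}, $\beta:\Mcal_0\to\mathscr F^\times$ is an equivariant homomorphism.

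\begin{lemma}\label{lemma:product}
Let $g\in\Mcal_0$ belong to the lattice $mM_2(\Zb)$, and write $c(a,b,d)=c_g(\smat{-a}{-b}0d)$. For $\Im(z_2)$ large in terms of $z_1$,
\[
\beta(g)=\varepsilon\,C_g^{24}\,\ebf(\rho_1z_1+\rho_2z_2)\prod_{\substack{a>0\text{ or }a=0<d\\ b\in\Qb/m\Zb}}
\Big(1-\ebf\Big(\frac{dz_1+az_2+b}m\Big)\Big)^{48c(a,b,d)} .
\]
Here $\varepsilon$ is a root of unity, $\rho_i\in\Qb$, and $C_g=\prod_{0\neq b\in\Qb/m\Zb}(1-\ebf(b/m))^{c(0,b,0)}$.
\end{lemma}

\begin{proof}
Let $\Psi$ be attached to $\tilde g=\Delta^{-1}g\otimes1_{\hat\Lambda}$, and let $e=\smat0{-m}00$. By \cite[Theorem 13.3]{Borcherds98}, in each Weyl chamber at $e$ the function $\Psi(Z,1)$ is a constant times
\[
\ebf((\rho,Z))\prod_{\lambda}\big(1-\ebf((\lambda,Z))\big)^{2c_{\tilde g}(\lambda)} .
\]
Here $(e,Z)=1$, and $\lambda$ runs through the positive elements of $e^\perp/\Zb e$. Crossing a wall multiplies the constant by a root of unity.

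The orthogonal complement of the antidiagonal matrices in $V\oplus(\Lambda\otimes\Qb)$ is indefinite. By strong approximation, $\Psi(Z,h_1)=\Psi(\gamma^{-1}Z,1)$ for a rational element $\gamma$ of its spin group. So the expansion of $h_1\Psi$ has the same constant, up to a root of unity. The expansion of $\Psi/h_1\Psi$ therefore has a root of unity as its constant.

Now take the quasi-pullback. The vectors whose component in $V$ is not in $\Qb e$ give the displayed product, by \eqref{eq:cpi}. Those with component in $\Qb e\setminus\Zb e$ give $C_g^{24}$ times a root of unity. Those with component in $\Zb e$ give, after division by the linear factors, a fixed constant to a power proportional to $c_g(0)=0$.
\end{proof}

Let $\Uc$ be the group of modular units on $\Hb$, with complex coefficients and for all congruence subgroups. Let $I\subset V$ be the plane of matrices with zero first column. Put
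\[
\beta_0(g)(z_1):=\lim_{z_2\to i\infty}\ebf(-\rho_2z_2)\beta(g).
\]
The statements below have analogues for the second column, using the cusp $0$. They also have analogues with the two variables exchanged and rows in place of columns. The proofs are the same.

\begin{lemma}\label{lemma:units}
The map $\beta_0:\Mcal_0\to\Uc$ is an $\SL_2(\hat\Zb)\times1$-equivariant homomorphism. If $c_g\equiv0\bmod M$ on $I$, then $\beta_0(g)$ is a $48M$-th power in $\Uc$. For all $g\in\Mcal_0$, the function $\beta(g)$ is a $48$-th power in $\mathscr F$.
\end{lemma}

\begin{proof}
Equivariance is clear, and it shows that $\beta_0(g)$ is a modular function. The exponent $c(0,b,d)$ depends only on $\pm(b,d)\bmod m$, and it vanishes on the zero class. Up to a constant and a power of $\ebf(z_1)$, the factors from one such class form a Siegel function, or a Weber function if the class has order two. These lie in $\Uc$ \cite{KL81}. The remaining power of $\ebf(z_1)$ is modular, hence trivial. This proves the first two assertions.

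The divisor of $\beta(g)$ is divisible by $48$, so $\beta(g)=\psi^{48}$ with $\psi$ meromorphic on $\Hb^2$. A small congruence subgroup in the first variable acts on $\psi$ by the same character as on $\beta_0(g)^{1/48}\in\Uc$. The same holds in the second variable. So $\psi$ is invariant under a congruence subgroup. Its coefficients lie in $\Qb^\ab$, because $C_g$ is a square in $\Qb^\ab$, as one sees by pairing $b$ with $-b$.
\end{proof}

\begin{prop}\label{prop:bounded}
For each prime $\ell$ there is a power $M_0$ of $\ell$ with the following property. Let $M$ be a power of $\ell$, let $P\in\Pb$ vanish on $I$, and let $g\in\Mcal_0$ satisfy $g\equiv\vec fP\bmod M$. Write $\beta_0(g)=\omega^M$ with $\omega\in\Uc$. If $k\in\Gamma\times1$ fixes $P$ in $\Pb\otimes\Zb_\ell$, then
\[
\frac{k\omega}\omega\,\beta_0\Big(\frac{g-kg}M\Big)\in\mu_{M_0}.
\]
\end{prop}

\begin{proof}
Let $\Pb_I\subset\Pb$ be the sublattice of polynomials vanishing on $I$. Consider the triples $(P,g,\omega)\in(\Pb_I/M)\times\Mcal_0\times\Uc$ with $g\equiv\vec fP\bmod M$ and $\omega^M=\beta_0(g)$, modulo the triples $(0,Mg,\beta_0(g))$. By Proposition \ref{prop:dense} and Lemma \ref{lemma:units}, they form an extension of $\Pb_I/M$ by $\mu_M$. It is killed by $M$, and $\Gamma$ acts on it continuously. It thus defines a class in $H^1(\Gamma,\Pb^\vee/M)$, where $\Pb^\vee=\Hom(\Pb_I,\Zb_\ell)$. The displayed quantity is $(k-1)(P,g,\omega)$, so it is killed by any integer that kills this class.

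It remains to bound the exponent of $H^1(\Gamma,\Pb^\vee/M)$ independently of $M$. The factor of $\Gamma$ away from $\ell$ acts trivially and has finite abelianization. For the factor $\Gamma_\ell$, it suffices that $H^i(\Gamma_\ell,\Pb^\vee)$ is finite for $i=1,2$. By Lazard \cite[V.2]{Lazard65}, these groups are finitely generated over $\Zb_\ell$ and embed rationally into the cohomology of $\mathfrak{sl}_2$. That vanishes in degrees $1$ and $2$ by Whitehead's lemmas.
\end{proof}

\section{Proofs of Theorems}\label{sec:pfs}

\subsection{Proof of Theorem \ref{thm:orth}}\label{subsec:pforth}
Write $p_{z_0}=\sum\lambda_jp_j$ with $p_j$ rational. The $p_j$ are harmonic of degree $2r$ and integer-valued on $L'$. They are polynomials in the quadratic forms of $V_0$ and $W$. So $\fb_j=\pi_{V_0}(fp_j)$ is integral and radial. By the hypothesis on $z_0$, and since $p_j(0)=0$, we have $\fb_j\in\Ac_0(W)$. Equations \eqref{eq:Phir} and \eqref{eq:seesaw} give
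\[
\Phi^r_L(z_0,t,f)=\sum_j\lambda_j\Phi(z_0,t\fb_j).
\]
By Theorem \ref{thm:A}, we can take $\alpha_j=A(\fb_j)^{-1}$. \qed

\subsection{Construction of the Algebraic Number}
We return to the setting of Theorem \ref{thm:GZ}. Put $E=E_1E_2$, $F=\Qb(\sqrt D)$ and $\fb=\vec fP_0$. Let $T\subset\HH_V$ be the torus of pairs in $E_1^\times\times E_2^\times$ with equal norms. If $F\ne\Qb$, then $V=W_\Qb$ for a binary $F$-space $W$ with CM field $E$ \cite[section 2.5]{Li23}, and we put $V_0=0$. If $F=\Qb$, then $z_0$ is a rational plane $W$, and $V_0=W^\perp$. By hypothesis, $c_{\vec fP}$ vanishes on $V_0$ for all $P\in\Pb$.

When $V_0\neq0$, some of our auxiliary functions have zeros and poles through $z_0$. Let $\mathcal Y=\{z_1\}\times\Hb$, a curve transversal to all the $\lambda^\perp$. The value at $z_0$ of a function in $\mathscr F$ will mean the value of its restriction to $\mathcal Y$. For $0\ne y\in V_0$ we have $(y,Z(z_1,z))=(z-z_2)\,l(y)$ with $l(y)\in E^\times$.

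Consider the forms $\gb=g+g'P_0\in\Ac(V)$, with $g,g'$ plain, that satisfy
\begin{equation}\label{eq:side}
c_\gb(0)=0,\qquad\sum_{y\in V_0}c_\gb(y)=0 .
\end{equation}
On them we define the homomorphism
\[
A_V(\gb):=A(\pi_{V_0}\gb)\prod_{0\ne y\in V_0}l(y)^{24c_\gb(y)} .
\]
By Lemma \ref{lemma:compat}(1), $A_V(g)=\beta(g)(z_0)$ for plain $g$.

Suppose that $\sigma\in\Gal(\bar\Qb/E)$ and $t\in T(\hat\Qb)$ satisfy $\sigma[z_0,1]=[z_0,t]$. Then
\begin{equation}\label{eq:recip}
\sigma A_V(\gb)=A_V(t\gb).
\end{equation}
Indeed, $t$ differs from the element of $\hat E^\times$ in Theorem \ref{thm:A} by an element of $T(\Qb)$. The latter acts on $W$ through $E^\times$, permutes $V_0$, and multiplies all $l(y)$ by one constant. So it does not change $A_V$.

Now put
\[
x:=A_V(\fb).
\]
If $\sigma$ fixes $H$, we can take $t\in K$ in \eqref{eq:recip}. Hence $x\in H^\times$. For any prime power $M=\ell^k$, Proposition \ref{prop:dense} gives a $K^\ell$-invariant plain form $g\equiv\fb\bmod M$ satisfying \eqref{eq:side}. Then
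\begin{equation}\label{eq:limit}
x=\beta(g)(z_0)\cdot A_V\Big(\frac{\fb-g}M\Big)^M .
\end{equation}
We will use that $H^\times$ modulo torsion is a free abelian group, and the following theorem of Schinzel \cite{Schinzel77}.
\begin{itemize}
\item[(K)] Let $w_H$ be the number of roots of unity in $H$. If $y\in H^\times$ is an $M$-th power in an abelian extension of $H$, then $y^{w_H}$ is an $M$-th power in $H$.
\end{itemize}

\begin{prop}\label{prop:arch}
For all $\sigma\in\Gal(\bar\Qb/\Qb)$ we have $\log|\sigma x|=24\,\sigma(\sqrt D)^r\,G_{r+1,f}(z_1^\sigma,z_2^\sigma)$.
\end{prop}

\begin{proof}
If $\sigma$ fixes $E$, this follows from Theorem \ref{thm:A} together with \eqref{eq:seesaw}, \eqref{eq:Phir} and \eqref{eq:PhiG}. Neither side changes when $\sigma$ is followed by complex conjugation. This settles the case $F=\Qb$.

Let $F\ne\Qb$, and write $\sigma[z_0,1]=[z_0',k]$ with $k\in K$. Let $P_0'$ and $x'$ be attached to $z_0'$, and put $\epsilon=(\sigma(\sqrt D)/\sqrt D)^r$. The element $k$ describes the action of $\sigma$ on Tate modules. So it carries $[\sqrt{d_i}]$ to $[\sigma\sqrt{d_i}]$, and $kP_0=\epsilon P'_0$. For $g$ as in \eqref{eq:limit} we thus have
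\[
\sigma(\beta(g)(z_0))=\beta(kg)(z_0'),\qquad kg\equiv\epsilon\vec fP_0'\bmod M .
\]
Hence $\sigma(x)/x'^{\,\epsilon}\in H^\times$ is an $M$-th power in $E^\ab$ for every prime power $M$. By (K) it is a root of unity. Now apply the case $\sigma=1$ to $z_0'$.
\end{proof}

\begin{prop}\label{prop:finite}
If $p\nmid\gcd(N,D)$, then $\ord_\varpi(x)=24\,\Sigma$, where $\Sigma$ is the right side of \eqref{eq:factor}.
\end{prop}

\begin{proof}
Take $\ell\nmid2Np(p-1)$ in \eqref{eq:limit}. The $\ell$-power torsion of the $\mathcal E_i$ is defined over $\Rc$. So by \eqref{eq:recip}, $A_V((\fb-g)/M)$ lies in the fraction field of $\Rc$. It therefore suffices to show, for all powers $M$ of $\ell$, that
\begin{equation}\label{eq:goal}
\ord_\varpi\beta(g)(z_0)\equiv24\,\Sigma\pmod M .
\end{equation}

The function $\beta(g)$ lives on $Y\times Y$, where $Y$ is the modular curve of level $\Gamma_0(N)\cap\Gamma(\ell^n)$ with $n$ large. We use its model over $\Rc$ from \cite{KM85}. If $p\nmid N$, the model is smooth with irreducible special fibre. If $p\mid N$, then $p\nmid d_i$ and $p$ splits in $\Oc_i$, so the $p$-part of $C_i$ is multiplicative or \'etale. We then keep only the open part of the model where this holds. It is smooth, and its special fibre has two components, which contain the cusps $\infty$ and $0$ in their closures.

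By the $q$-expansion principle and Lemma \ref{lemma:product}, the multiplicity of $\beta(g)$ along a vertical component is $24\ord_\varpi(C_{\gamma g})$ for some $\gamma\in\SL_2(\Zb)^2$. Take $m$ divisible by $M$ in that lemma. Only the factors with $b/m\in\Zb[1/p]$ contribute. Their exponents are divisible by $M$, because $g\equiv\vec fP_0$ and $P_0$ is homogeneous of positive degree. As $\ell\nmid p(p-1)$, all vertical multiplicities are divisible by $M$.

For $\mu\in L/ML$, let $\Zc(m,\mu)\to Y\times Y$ classify the isogenies of degree $m$ that respect the cyclic subgroups and have matrix $\mu$ on the $M$-torsion. Its complex fibre is the sum of the $\lambda^\perp$ with $\lambda\in\mu+ML$ and $\det\lambda=m$. So, modulo $M$, the divisor of $\beta(g)$ is the closure of the generic fibre of
\[
24\sum_{m,\mu}c(-m)P_0(\mu)\,\Zc(m,\mu).
\]
The local ring at the reduction of $z_0$ is factorial. Hence $\beta(g)=\varphi_0\varphi_1^M$, where $\varphi_0$ is a local equation for this closure. The value $\varphi_1(z_0)$ is finite and non-zero, and it lies in the fraction field of $\Rc$. It remains to compute $\ord_\varpi\varphi_0(z_0)$.

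If $p\nmid N$, then $\Zc(m,\mu)$ is flat over $\Rc$, and its local branches are Cartier divisors \cite[6.8]{KM85}. The branch through an isogeny $\phi$ of the reductions meets the section $z_0$ with multiplicity $\max\{k:\phi\in\Hom_k(m)\}$. Traces and degrees can be computed on Tate modules, so \eqref{eq:Legendre} gives
\[
P_0(\mu)\equiv(m\sqrt D)^r\,\mathscr P_r\big(n(\phi)/m\sqrt D\big)\pmod M .
\]
This proves \eqref{eq:goal}.

If $p\mid N$, the $\mathcal E_i$ are canonical lifts of ordinary curves. So every element of $\Hom_1(m)$ lifts to $\Rc$, compatibly with the $C_i$. By the hypothesis on $z_0$, there is no such element when $c(-m)\ne0$. Both sides of \eqref{eq:goal} are then zero modulo $M$.
\end{proof}

The sum $\Sigma$ is even, since $\phi$ and $-\phi$ contribute equally. If the orders $\Oc_i$ are maximal at $p$, we may take $\Rc$ unramified over $H$. Indeed, inertia then acts on the prime-to-$p$ torsion through $\Oc_i^\times$, so a twist has good reduction \cite{ST68}.

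\subsection{Extraction of Roots}
Let $\ell\in\{2,3\}$, and let $\nu\in\{16,3\}$ be the $\ell$-part of $48$. Put $w=\ell$ if $\ell\in\{u_1,u_2\}$, and $w=1$ otherwise.

\begin{prop}\label{prop:root}
Up to a root of unity, $x$ is a $\nu w$-th power in $H$.
\end{prop}

\begin{proof}
By symmetry we may assume $w\mid u_1$. Let $\mathsf C\subset\Oc_1^\times/\pm1$ be the subgroup of order $w$, acting through $\Gamma_0(N)\times1$, and let $\Nm$ be the sum of its elements. Since $\mathsf C$ fixes $\mathcal Y$ pointwise,
\begin{equation}\label{eq:norm}
\beta(\Nm g)=\beta(g)^w\quad\text{on }\mathcal Y,\qquad g\in\Mcal_0 .
\end{equation}
There is an integral form $B$ with $\Nm B=q_1^r$. For $w>1$ this holds because $q_1$ is equivalent to $X^2+Y^2=\Nm(X^2)$ or to $X^2+XY+Y^2=\Nm(-XY)$. Put $P=P_{B,q_2}$, so that $\Nm P=P_0$.

Let $M$ be a large power of $\ell$. Choose a $K^\ell$-invariant plain form $g\equiv\vec fP\bmod M$ satisfying \eqref{eq:side}. By Lemma \ref{lemma:units}, there is $\psi\in\mathscr F$ with $\psi^\nu=\beta(g)$. Then
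\[
y:=\psi(z_0)\,A_V\Big(\frac{\fb-\Nm g}{\nu w}\Big)
\]
satisfies $y^{\nu w}=x$. For $\sigma$ fixing $H$, and $t\in K\cap T(\hat\Qb)$ as in \eqref{eq:recip}, we have
\[
\frac{\sigma y}y=\chi(t)(z_0),\qquad\chi(t):=\frac{t\psi}\psi\,\beta\Big(\frac{(1-t)\Nm g}{\nu w}\Big).
\]
By \eqref{eq:norm}, $\chi(t)^{\nu w}=1$ on $\mathcal Y$. So $\chi(t)$ is constant on $\mathcal Y$. Write $\Oc^1_{i,\ell}$ for the group of elements of norm one in $\Oc_i\otimes\Zb_\ell$.

\emph{Step 1: $\chi(t_1)=1$ on $\mathcal Y$ for $t_1\in\Oc^1_{1,\ell}\times1$.}
Separate the term $a_2^r$ of $P$ from the others. By (P), and because $r\ge1$, this writes $P=P'+P''$, where $P'$ vanishes on $I$ and $P''$ vanishes on the matrices with zero second column. Both $\Nm P'$ and $\Nm P''$ are fixed by $t_1$. Split $g$ into two elements of $\Mcal_0$ accordingly, and factor $\psi$ and $\chi(t_1)$ in the same way. By symmetry, it suffices to treat the case where $P$ vanishes on $I$.

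Write $\beta_0(g)=\omega^M$. The leading coefficient of $\psi$ as the second variable tends to $i\infty$ is a constant times $\omega^{M/\nu}$. The unit $\omega_1=\prod_{\gamma\in\mathsf C}\gamma\omega$ satisfies $\omega_1^M=\beta_0(\Nm g)$. At $z_1$ we have $\omega_1=\omega^w$ and $t_1\omega_1=(t_1\omega)^w$. Passing to the cusp along $\mathcal Y$, we find
\[
\chi(t_1)|_{\mathcal Y}=\left(\frac{t_1\omega_1}{\omega_1}\,\beta_0\Big(\frac{(1-t_1)\Nm g}M\Big)\right)^{M/\nu w}.
\]
By Proposition \ref{prop:bounded}, this equals $1$ when $M$ is large.

\emph{Step 2: the action of $1\times\Oc^1_{2,\ell}$ and of $K^\ell$.}
Repeat Step 1 with $\mathsf C$ replaced by the trivial group. The quotient in question is then constant on all of $\Hb^2$, and we get
\begin{equation}\label{eq:exact}
k\psi=\psi\cdot\beta\big((kg-g)/\nu\big)
\end{equation}
for every $k\in\Gamma\times1$ that fixes $P'$ and $P''$. Now exchange the variables, and split $P$ by separating the term $X^{2r}$ of $B$. This gives \eqref{eq:exact} for every $k\in1\times\Gamma$ that fixes $q_2$ $\ell$-adically. In particular, \eqref{eq:exact} holds for $k\in1\times\Oc^1_{2,\ell}$, and $\psi$ is fixed by $K^\ell\cap(\Gamma\times\Gamma)$.

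The group $K^\ell$ is generated by this subgroup and by the diagonal elements that act on Fourier coefficients through $\Gal(\Qb^\ab/\Qb(\mu_{\ell^\infty}))$. Such an element multiplies $\psi$ by a constant, which we compute on the leading coefficient $(\varepsilon C_g^{24})^{1/\nu}$. The product $C_g^{24/\nu}$ has integral exponents, by Lemma \ref{lemma:input} when $\ell=2$. It is fixed because $g$ is $K^\ell$-invariant. Since $\beta(g)$ is fixed as well, $\varepsilon\in\pm\mu_{\ell^\infty}$, and so $\varepsilon^{1/\nu}\in\pm\mu_{\ell^\infty}$. Hence $K^\ell$ fixes $\psi$.

\emph{Step 3: $y\in H(\mu_{\ell^\infty})$.}
If $\sigma$ fixes $H(\mu_{\ell^\infty})$, then $t$ has determinant one at $\ell$. So $t=t_1t_2k$, with $t_1$ as in Step 1, $t_2\in1\times\Oc^1_{2,\ell}$ and $k\in K^\ell$. Put $g'=t_1(t_2g-g)/\nu w\in\Mcal_0$. By Step 2,
\[
\chi(t)=\chi(t_1)\,\beta(g')^w\,\beta(\Nm g')^{-1}.
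\]
This equals $1$ on $\mathcal Y$, by Step 1 and \eqref{eq:norm}.

\emph{Step 4: descent to $H$.}
Suppose that $\ell=3$ or $\sqrt{-1}\in H$. Then $\Gal(H(\mu_{\ell^\infty})/H)$ is procyclic, with a generator $\gamma\ne1$ in $\Zb_\ell^\times$. As $\gamma-1$ is surjective on $\mu_{\ell^\infty}$, the cocycle $\sigma y/y$ is a coboundary. So $y\in H^\times\mu_{\ell^\infty}$, as required.

There remains the case $\ell=2$ and $\sqrt{-1}\notin H$, in which $w=1$. If $D$ is even, then $x=x_1^2$ with $x_1=A_V(\fb/2)\in H$, by Lemma \ref{lemma:input}. Lemma \ref{lemma:units} and the analogue of \eqref{eq:limit} show that $x_1$ is a $16$-th power in $E^\ab$. Since $4\nmid w_H$, it follows from (K) that $x_1^2$ is a $16$-th power in $H$.

If $D$ is odd, then $2$ is unramified in $H$. The procyclic argument over $H(\sqrt{-1})$ lets us multiply $y$ by an element of $\mu_{2^\infty}$ so that it lies in this field. The ratio of $y$ to its conjugate over $H$ then lies in $\mu_4$. So $y\in(1+\sqrt{-1})^jH^\times$ for some $j$. By Proposition \ref{prop:finite} and the remarks after it, the valuations of $x$ at the primes of $H$ above $2$ are divisible by $16$. Hence $j$ is even, and $y\in H^\times\mu_4$.
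\end{proof}

\subsection{Proof of Theorems \ref{thm:GZ} and \ref{thm:factor}}
By Proposition \ref{prop:root}, the class of $x$ in $H^\times$ modulo torsion is divisible by $48\operatorname{lcm}(u_1,u_2)$. This number is $48u$ unless $d_1=d_2\in\{-3,-4\}$ and $\gcd(N,D)=1$.

In that case $H=E$ has class number one and finitely many units. Proposition \ref{prop:finite} applies at every prime, with $\Rc$ unramified over $H$. It therefore suffices to show that $2u_1^2$ divides $\Sigma$. The group $(\Oc_1^\times\times\Oc_2^\times)/\pm1$ has order $2u_1^2$. It acts on $\Hom_k(m)$ and preserves $n(\phi)$. An orbit that is not free has $2u_1$ elements, and it consists of isogenies with $\phi[\sqrt{d_1}]=\pm[\sqrt{d_2}]\phi$. Each of these has weight $(\pm md_1)^r$, which is divisible by $u_1$. So $2u_1^2\mid\Sigma$.

In all cases, then, $x$ is a root of unity times $\alpha^{48u}$ for some $\alpha\in H^\times$. Propositions \ref{prop:arch} and \ref{prop:finite} show that this $\alpha$ satisfies the formulas of Theorems \ref{thm:GZ} and \ref{thm:factor}. By \eqref{eq:limit} and (K), it is independent of all auxiliary choices up to a root of unity. \qed

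\begin{rmk}
The uniqueness in Theorem \ref{thm:GZ} refers to the number $\alpha$ characterized by \eqref{eq:limit}, and Theorem \ref{thm:factor} concerns this number. The archimedean identities alone determine $\alpha$ only up to an element all of whose conjugates have absolute value one. When $\gcd(N,D)=1$, they determine it up to a root of unity once \eqref{eq:factor} is imposed.
\end{rmk}

\end{document}
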